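\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{df}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem*{rque}{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Cr}{C^*_r}

\title{Divisibility of the unit in the reduced $C^*$-algebra \\ of a torsion-free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We construct a two-generator torsion-free group whose reduced $C^*$-algebra contains the
  universal UHF algebra as a unital subalgebra. It follows that the canonical map from the
  abelianization of a torsion-free group to the $K_1$-group of its reduced $C^*$-algebra need
  not be injective: the rational injectivity theorem of Elliott and Natsume is optimal. We also
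  obtain torsion-free groups whose reduced $C^*$-algebras have no $K$-theory with finite
  coefficients.
\end{abstract}

We show in this paper that the Baum--Connes map of a torsion-free group can fail to be injective
on one-dimensional classes. For any discrete group $\Gamma$, the unitaries of the regular
representation define a homomorphism
\[
  \kappa_\Gamma : \Gamma^{\rm ab}\to K_1(\Cr\Gamma), \qquad g\mapsto[\lambda(g)].
\]
Elliott and Natsume \cite{EN} proved that its kernel consists of torsion elements, see also
\cite{BV}. Elements of finite order in $\Gamma$ always lie in the kernel. If $\Gamma$ is
torsion-free, however, $\kappa_\Gamma$ is the restriction of the assembly map to a copy of
$\Gamma^{\rm ab}$ in $K_1(B\Gamma)$ \cite{Matthey}, so that the Baum--Connes conjecture
\cite{BCH} predicts its injectivity. As far as we know, this case of the conjecture has remained
open. We prove that it is false, and that the kernel can be the whole torsion subgroup of
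$\Gamma^{\rm ab}$.

The cause lies in dimension zero. We construct a two-generator torsion-free group $G$ such that
$\Cr G$ contains a unital copy of the universal UHF algebra (Theorem~\ref{thm:main}). Thus
$\Cr G$ is an algebra of $n\times n$ matrices for every $n$, and the class $[1]\in K_0(\Cr G)$ is
divisible by every integer. This cannot happen for a $K$-amenable group \cite{Cuntz,JV}, whose
trivial representation provides a Fredholm module of index one over the reduced algebra.

Counterexamples to the conjecture with coefficients were derived by Higson, Lafforgue and
Skandalis \cite{HLS} from groups containing expanders \cite{Gromov,Osajda}. The first ones
without coefficients appeared in three recent preprints of OpenAI. They give a torsion-free group
in which the Bott class of a subgroup $\ZZ^2$ vanishes \cite{OA1}, a torsion-free group with a
projection of trace in $(0,1/2)$ \cite{OA2}, and a group with torsion having a projection of
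irrational trace \cite{OA3}; see also \cite{Yu} for prescribed traces. These statements concern
a two-dimensional class of infinite order and the range of the trace. They say nothing about
$\kappa_\Gamma$ or about the divisibility of $[1]$.

We use no result of these preprints, but we owe to them the plan of our analytic construction: a
tower of expanders labelled by a small alphabet, random nilpotent voltages, an ordering of the
copies of this graph in the Cayley graph, and an infinite cancellation along the tower. Our tower
is a different, arithmetic one. It allows us to cancel all the $K$-theory of a nilpotent Lie
group, equivariantly with respect to a finite group. The passage from this cancellation to the
divisibility of the unit is the other new ingredient.

\bigskip

The first section deals with graphical small cancellation groups. We show that certain elements
of the group algebra act in the regular representation almost as they do on the defining graph.

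In the second section we build the graph, and use it to approximate Toeplitz operators over a
nilpotent group by matrices over a reduced group $C^*$-algebra.

The third section is devoted to $K$-theory. We first cancel an equivariant Euler class. A
Kan--Thurston construction then removes the finite group and makes a fixed multiple of the unit
highly divisible. Finally a power operation brings this multiple down to one.

\section{Sheets in graphical small cancellation groups}

We describe here the Cayley graph of a graphical small cancellation group as a well-ordered union
of copies of the defining graph, each attached to the previous ones along a tree. The diagram
arguments are of a standard kind \cite{Gruber}. The ordering, and the use of cycles to control
torsion, follow \cite{OA1,OA3}.

\bigskip

Groups act on graphs on the right. A path is \emph{reduced} if it does not backtrack. Let $B$ be a
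finite connected graph, let $P$ be a connected graph with a free action of a group $\Lambda$, and
let $P\to B$ be a surjective $\Lambda$-invariant immersion. The \emph{label} of a path in $P$ is
its image in $B$.

\begin{df}
  A \emph{piece} is either a single edge of $P$, or a path whose label is also carried by a path
  which is not one of its $\Lambda$-translates. We say that $P$ satisfies $C(200)$ if every closed
  path made of fewer than $200$ pieces is null-homotopic in $P$.
\end{df}

We assume $C(200)$ throughout this section. Let $\Gamma$ be the quotient of $\pi_1(B)$ by the
normal closure of the image of $\pi_1(P)$, and let $Y\to B$ be the corresponding covering. The
group $\Gamma$ acts freely and transitively on the set of lifts $\varphi:P\to Y$, and two lifts
which agree at one vertex are equal. A \emph{sheet} is a lift taken up to composition with
$\Lambda$. The sheets cover $Y$.

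Join two sheets when their images meet. This gives a connected graph; let $|Q|$ be the distance
in it from $Q$ to a fixed sheet $P_0$. We choose a well-ordering $(P_\alpha)$ of the sheets for
which $|P_\alpha|$ is non-decreasing.

\begin{lem}\label{lem:diagram}
  \begin{enumerate}
  \item Every lift $P\to Y$ is injective, so that sheets can be seen as subgraphs of $Y$.
  \item Put $O_\alpha=P_\alpha\cap\bigcup_{\beta<\alpha}P_\beta$. Any two vertices of $O_\alpha$
    are joined in $P_\alpha$ by at most $14$ pieces.
  \end{enumerate}
\end{lem}

\begin{proof}
  Consider a closed path in $Y$ written as $\varphi_1\gamma_1\cdots\varphi_n\gamma_n$, where the
  $\varphi_i$ are lifts and the $\gamma_i$ are paths in $P$, called the \emph{sides}. By van
  Kampen's lemma it is the outer contour of a finite connected plane graph $D$ mapped to $Y$, in
  which the contour of each bounded face is given as $\varphi\gamma$ with $\gamma$ closed in $P$.
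  The sides and the bounded faces are called \emph{cells}. We mark the $n$ positions of the outer
  contour where the sides end.

  We use two families of such diagrams. If point 1 fails, we take $n=1$ and allow all non-closed
  paths $\gamma_1$.

  For point 2, once point 1 is known, let $x\in P_\alpha\cap Q$ and $x'\in P_\alpha\cap Q'$ be
  distinct, with $Q$, $Q'$ earlier than $P_\alpha$. Geodesics from $Q$ and $Q'$ to $P_0$ avoid
  $P_\alpha$. Following them to their first common sheet $R$, we get a cycle
  $P_\alpha,Q,\dots,R,\dots,Q'$ of distinct sheets. We choose a common vertex for each consecutive
  pair, taking $x$ and $x'$ next to $P_\alpha$. We allow all sides which join these vertices in
  these sheets, $\gamma_1$ being the one in $P_\alpha$.

  In both cases we minimize the number of faces of $D$, and then the number of edges. This has
  three consequences.
  \begin{itemize}
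  \item[--] No face is null-homotopic in $P$. Otherwise we could omit it from the expression of
    the outer contour as a product of conjugates, and apply van Kampen's lemma again.
  \item[--] No edge has the same cell on both sides. Such an edge is a bridge, and it cuts off a
    smaller diagram bounded by a subpath of the cell. This subpath is closed in $P$, by minimality
    in the first case and by point 1 in the second. So the bridge and the subdiagram can be
    deleted. In particular every vertex of valence one is marked.
  \item[--] The two lifts to $P$ of an edge of $D$ are not $\Lambda$-translates of each other.
    Otherwise the two cells belong to the same sheet, so one of them is a face. After translating
    its lift we can delete the edge and merge the two cells.
  \end{itemize}
  Suppress the unmarked vertices of valence two. The edges become \emph{arcs}, and every arc is a
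  piece. Hence every face has at least $200$ arcs.

  Draw a circle around $D$ carrying one node for each side, put one node in each face, and draw
  across each arc a chord joining the nodes of its two cells. The disc is divided into polygons,
  one for each vertex of $D$, and the number of edges of a polygon is the valence of the vertex
  plus the number of its marks. This is at least three, except for bigons made of a chord and an
  edge of the circle. If two bigons share their chord, then $D$ is a single arc, $n=2$, and
  $\gamma_1$ is a piece. Otherwise we erase the chord of each bigon, and triangulate all polygons
  by diagonals. Adjacent nodes correspond to sheets which meet. If there are $I$ interior nodes,
  Euler's formula gives $2I+n-2$ triangles.

  In a triangle without an edge on the circle, we give weight $1/3$ to each corner. In the other
  triangles we give weight $1/2$ to the corners adjacent to exactly one edge of the circle, and
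  weight $0$ to the remaining ones. The total weight is at most $2I+n-2$.

  1. An interior node has at least $200$ corners, and at most one of them has weight zero. So it
  has weight at least $2$, and $2I\le 2I-1$. This is absurd.

  2. Suppose that a node with sheet $Q''$ is opposite to an edge of the circle which lies on one
  of the two geodesics and joins sheets at distances $i$ and $i+1$. Then $i$ is $|Q''|$ or
  $|Q''|-1$. Counting also the two edges at $P_\alpha$, a node is opposite to at most six edges of
  the circle. So every interior node has weight at least $2$.

  Consider a node of the circle other than $P_\alpha,Q,Q',R$. The distances of its two neighbours
  differ by two, so that they are not adjacent. The node therefore has two corners of weight
  $1/2$. It follows that $P_\alpha$ has weight at most $(n-2)-(n-4)=2$. It has at most seven
  corners of weight zero, hence at most $13$ corners and at most $12$ chords. At most two of its
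  chords were erased, so $\gamma_1$ has at most $14$ arcs.
\end{proof}

\begin{prp}\label{prp:sheets}
  \begin{enumerate}
  \item For $\alpha>0$ the graph $O_\alpha$ is connected, and the vertices of $P_\alpha$ within
    distance $50$ of it span a tree in $P_\alpha$.
  \item The group $\Lambda$ embeds in $\Gamma$ as the stabilizer of a sheet. Every element of
    prime order of $\Gamma$ is conjugate into $\Lambda$.
  \end{enumerate}
\end{prp}

\begin{proof}
  1. Each vertex $v$ under consideration is joined to a fixed vertex of $O_\alpha$ by a path
  $\gamma_v$ made of at most $64$ pieces. For an edge $e$ from $v$ to $v'$, the loop
  $\gamma_v e\gamma_{v'}^{-1}$ is null-homotopic. So these vertices span a forest, and it remains
  to see that $O_\alpha$ is connected.

  By definition of $Y$, the group $Z_1(Y)$ of finite integral cycles is spanned by the subgroups
  $Z_1(P_\beta)$. In a finite sum of cycles $z_\beta\in Z_1(P_\beta)$, the last non-zero term is
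  not supported in the forest $O_\beta$. Hence $Z_1(Y)=\bigoplus Z_1(P_\beta)$, and a cycle
  supported in $\bigcup_{\beta\le\alpha}P_\beta$ has no component of index greater than $\alpha$.

  Now join two vertices of $O_\alpha$ by a path $\gamma$ in $P_\alpha$ and by a path $\gamma'$ in
  the connected graph $\bigcup_{\beta<\alpha}P_\beta$. Writing
  $\gamma-\gamma'=\sum_{\beta\le\alpha}z_\beta$, we see that the chain $\gamma-z_\alpha$ is
  supported in $O_\alpha$. So the two vertices lie in the same component.

  2. Fix a lift $\varphi$. For $h\in\Lambda$ there is a unique $g_h\in\Gamma$ such that
  $\varphi(xh)=\varphi(x)g_h$. This defines a homomorphism onto the stabilizer of the sheet, and
  it is injective because $\varphi$ is.

  If a subgroup $C$ of prime order stabilizes no sheet, then $Z_1(Y)$ is an induced $C$-module.
  So are the chain groups of $Y$. The exact sequence $0\to Z_1(Y)\to C_1(Y)\to C_0(Y)\to\ZZ\to0$
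  then shows that the Tate cohomology of $C$ with coefficients in $\ZZ$ vanishes, which is false.
\end{proof}

We now turn to operators. Let $K$ be a non-negative function on the oriented edges of $B$. For a
graph $Z$ immersed in $B$, we denote by $K^Z$ the operator on the $\ell^2$-space $\ell^2(Z)$ of
the vertices which maps $\delta_v$ to $\sum K(e)\delta_{v'}$, the sum being over the edges $e$
from $v$ to a vertex $v'$. Note that $K^Y$ is a finite matrix over $\lambda(\CC\Gamma)$. We put
\[
  \sigma^+(K)=\max_{v\in B}\Big(\sum_{e\text{ from }v}K(e)^2\Big)^{1/2},\qquad
  \sigma^-(K)=\max_{v\in B}\Big(\sum_{e\text{ to }v}K(e)^2\Big)^{1/2}.
\]
For a vertex $y$ of $Y$, let $\alpha(y)$ be the index of the first sheet containing it. Let
$W:\ell^2(Y)\to\bigoplus_\alpha\ell^2(P_\alpha)$ be the isometry which maps $\delta_y$ to
$\delta_y\in\ell^2(P_{\alpha(y)})$.

The next proof attaches to a vertex the edge leading towards the origin, as Julg and Valette do
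on trees \cite{JV}, and then splits paths as in Haagerup's inequality \cite{Haagerup}.

\begin{prp}\label{prp:transfer}
  Let $r\le 50$ and $\eta\le1$. Let $K_1,\dots,K_r$ be functions as above such that
  $K_s(e)K_{s+1}(e^{-1})=0$ for all $e$ and $s<r$. Assume that for $1\le s\le r$
  \[
    \|K_s^P\|\le1,\qquad \sigma^-(K_1)\cdots\sigma^-(K_s)\le\eta,\qquad
    \sigma^+(K_s)\cdots\sigma^+(K_r)\le\eta .
  \]
  Put $T^Z=K_r^Z\cdots K_1^Z$. Then
  $\|WT^YW^*-\bigoplus_\alpha T^{P_\alpha}\|\le 2(r+1)^2\eta$.
\end{prp}

\begin{proof}
  The operator $T^Z$ is a sum over reduced paths of length $r$, with non-negative weights. So we
  may bound the norm of a partial sum by adding paths to it.

  Let $D_\alpha$ be the set of vertices with $\alpha(y)=\alpha$. By Proposition~\ref{prp:sheets},
  an edge of $P_\alpha$ with both ends in $O_\alpha$ lies in $O_\alpha$. Hence the first sheet
  containing an edge with ends $y$, $y'$ has index $\max(\alpha(y),\alpha(y'))$. If
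  $y\in D_\alpha$ is within distance $r$ of $O_\alpha$ in $P_\alpha$, we call \emph{parent edge}
  of $y$ the first edge of the unique shortest path in $P_\alpha$ from $y$ to $O_\alpha$.

  Along a reduced path of length $r$ in $Y$, the index $\alpha(y)$ cannot rise and later fall.
  Otherwise some reduced subpath would leave some $O_\alpha$ and return to it inside $P_\alpha$,
  which contradicts Proposition~\ref{prp:sheets}. The vertices of minimal index therefore form a
  middle segment, contained in one $D_\alpha$. It is preceded by $i$ parent edges and followed by
  $i'$ reversed parent edges. We write accordingly $T^Y=\sum T_{i,i'}$.

  The operator $T_{i,i'}$ is dominated entrywise by a product of three operators. The first one
  follows $i$ parent edges. It has at most one non-zero entry in each column, so its norm is at
  most $\sigma^-(K_1)\cdots\sigma^-(K_i)$. The second one is a direct sum of products of
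  compressions of the $K_s^{P_\alpha}$, so it is a contraction. The third one has at most one
  non-zero entry in each row, and norm at most $\sigma^+(K_{r-i'+1})\cdots\sigma^+(K_r)$. Thus
  $\|T_{i,i'}\|\le\eta$ unless $i=i'=0$.

  Finally $\bigoplus T^{P_\alpha}-WT_{0,0}W^*$ is the sum over the paths of $P_\alpha$ which meet
  $O_\alpha$. These paths lie in a tree. Once a root is chosen, each of them makes $i$ steps
  towards the root and then $r-i$ steps away from it. The same estimate bounds the norm of this
  sum by $(r+1)\eta$.
\end{proof}

\section{A tower of expanders with nilpotent voltages}

This section provides the graphs to which we apply Proposition~\ref{prp:transfer}. We first
construct a labelled tower $X$ in which long paths are determined by their labels. A random
covering $P$ of $X$ will then satisfy $C(200)$, and its adjacency operators will approximate
prescribed Toeplitz operators. The outcome is Proposition~\ref{prp:approx}.

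\bigskip

Put $L=2^{205}$. Let $q$ be a large prime, and put $\FF=\FF_q$, $d=(q-1)/2$ and
$m=\lceil 5L\log_2q\rceil$. We also fix $k_0\ge100$ and put $n_0=mk_0$. For $c\in\FF$ and
$u\in\FF[t]$ we put
\[
  v_c=\begin{pmatrix}1\\c\end{pmatrix},\qquad \ell_c(x)=x_2-cx_1,\qquad
  g_c(u)x=x+tu\,\ell_c(x)v_c .
\]
Then $g_c(u)\in SL_2(\FF[t])$ and $g_c(u)g_c(u')=g_c(u+u')$. Let $\Omega_k$ be the set of vectors
$x\in\FF[t]^2$ of degree less than $k$ such that $x\equiv v_0 \bmod t$. The kernel $\Sigma$ of
$SL_2(\FF[t])\to SL_2(\FF)$ acts transitively on $\Omega_k$, by multiplication modulo $t^k$.

We need the following form of Drinfeld's theorem \cite{Drinfeld,Morgenstern}. Let
$\Sigma'\subset SL_2(\FF[t])$ contain a principal congruence subgroup, and let $\mathcal T$ be the
Bruhat--Tits tree of $SL_2(\FF((1/t)))$. Consider the $\Sigma'$-invariant functions on the
vertices of $\mathcal T$ which are square summable on the quotient, each orbit being weighted by
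the inverse of the order of its stabilizer. Then the adjacency operator has norm at most
$2\sqrt q$ on the orthogonal complement of the indicator functions of the two vertex classes.

\begin{lem}\label{lem:expansion}
  Let $k\ge2$, and let $\ell^2_0(\Omega_k)$ be the space of functions of sum zero. The operator
  matrix $(g_c(z))_{c,z\in\FF}$, acting on $\ell^2_0(\Omega_k)^{\FF}$, has norm at most $2\sqrt q$.
\end{lem}

\begin{proof}
  For $g\in\Sigma$, let $\phi(g)$ be the coefficient of $t$ in the upper right entry. This is a
  homomorphism to $\FF$, and $\phi(g_c(z))=z$. Let $\Sigma$ act on $\FF\times\Omega_k$ by
  $g(z,x)=(z+\phi(g),gx)$. Since $g_0(z)$ fixes $v_0$, the action is transitive, and its
  stabilizer $\Sigma'$ contains a principal congruence subgroup. Each group
  $U_c=\{g_c(z):z\in\FF\}$ acts freely.

  By \cite[II.1.6]{Serre}, the standard vertex $o$ of $\mathcal T$ has trivial stabilizer in
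  $\Sigma$, and its neighbours are pairwise inequivalent. For each $c\in\FF$ one of them has
  stabilizer $U_c$, and this group permutes simply transitively its neighbours in $\Sigma o$.

  A function $f$ of sum zero on $\FF\times\Omega_k$ thus gives a $\Sigma'$-invariant function
  supported in $\Sigma o$, to which Drinfeld's bound applies. The values of its image under the
  adjacency operator include the sums of $f$ over the $U_c$-orbits, all with weight one. Hence
  \[
    \sum_{c\in\FF}\sum_{x\in\Omega_k}\Big|\sum_{z\in\FF}f(z,g_c(z)x)\Big|^2\le4q\|f\|^2 .
  \]
  Replacing $z$ by $-z$ gives the statement.
\end{proof}

\begin{df}\label{df:tower}
  The graph $X^+$ is a union of \emph{blocks} indexed by $n\ge n_0$. Block $n$ has \emph{layers}
  $s=0,\dots,49$, and its layer $49$ is layer $0$ of block $n+1$. The \emph{level} of a layer is
  $\lfloor n/m\rfloor$ if $s\le24$ and $\lfloor(n+1)/m\rfloor$ if $s\ge25$. A layer of level $k$
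  is a copy of $\{1,\dots,d\}\times\Omega_k$; the vertex $(i,x)$ has \emph{index} $i$ and
  \emph{state} $x$.

  The layers $1,3,\dots,23$ and $26,28,\dots,48$ are called \emph{central}. They receive signs
  $\pm$ alternately along the tower, and a central verte\mbox{x} of index $i$ has \emph{colour}
  $\pm i\in\FF$. \emph{Step} $s$ is the following set of edges from layer $s-1$ up to layer $s$.
  \begin{enumerate}
  \item If $s\ne25$, the step is \emph{ordinary}. For all $i,i',x$ there is an edge from $(i,x)$
    to $(i',g_c(z)x)$, where $c$ is the colour of the central end and $z$ is the index of the
    other end. This edge has colour $c$.
  \item Step $25$ goes from a level $k$ to a level $k'\in\{k,k+1\}$. Each upper vertex $(i,x)$ is
    joined to the lower vertex $(i,\,g_0(a_1+a_2t+t^2)x \bmod t^k)$, where $(a_1,a_2)$ is the
    coefficient of $t^k$ in $x$. This edge has colour $0$.
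  \end{enumerate}
  The label of a vertex $(i,x)$ of level $k$ records $n\bmod m$, the layer $s<49$, the index $i$,
  the integer $j=\max(2k_0-k,0)$ and $x\bmod t^j$. For a central vertex of colour $c$, it also
  records the coefficient of $t^{k-1}$ in $\ell_c(x)$. The label of an edge records the labels of
  its ends. In step $25$, it also records the coefficients of $t^{k-3},\dots,t^k$ in the upper
  state.
\end{df}

There are finitely many labels, and distinct edges at a vertex have distinct labels. The labels
occurring in block $n_0$ occur only once. In step $25$ each lower vertex has $q^{2(k'-k)}$ upper
neighbours.

We discard some vertices. A vertex of level $k'$ and state $x$ is \emph{bad} if, for some $k$ with
$k_0\le k<k'$, the coefficients of $t^{-k-1},\dots,t^{-2k}$ in $t^{-k'}x$ all vanish. The
proportion of bad vertices in any layer is at most $\sum_{k\ge k_0}q^{-2k}\le1/q$.

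After removing them, we add a new vertex $*$. We join it to each vertex of the first layer by a
new path of length $200$, and we attach to it finitely many loops of length $200$, whose number is
specified later. All added vertices and edges get new, distinct labels. Let $X$ be the component
of $*$, and let $B$ be the finite graph of the labels occurring in $X$.

\begin{lem}\label{lem:tower}
  \begin{enumerate}
  \item Let $M\ge1$ be an integer, and let $\gamma$ be a path of length at most $Mk$ in the levels
    $\ge k$ of $X^+$, where $k\ge k_0$. The subgraph traced by $\gamma$ has first Betti number at
    most $(8M)^2$. If $\gamma$ is reduced, it crosses each edge at most $8M$ times.
  \item If a reduced path of $X\cap X^+$ starts at level $k$ and has length at least $20k$, no
    other path of $X$ has the same label.
  \item The proportion of each layer which lies outside $X$ is $O(1/q)$, with an absolute
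    constant.
  \end{enumerate}
\end{lem}

\begin{proof}
  Crossing an edge of colour $c$ transforms the state by some $g_c(u)$ with $u\ne0$, modulo the
  relevant power of $t$. Edges of a given colour form disjoint stars. Two consecutive edges of the
  same colour in a reduced path have parameters with $u+u'\neq0$. Indeed this sum is, up to sign,
  a sum of two indices, a difference of distinct indices, or a difference of distinct polynomials
  $a_1+a_2t+t^2$.

  So a reduced path defines a word in letters $g_c(u)$, with $u\ne0$ and consecutive colours
  distinct. Each letter comes from one or two edges, and $\deg u\le2$.

  1. A cycle in the levels $\ge k$ gives a cyclically reduced word $g$ with $r\ge2$ letters, which
  fixes a vector of $\Omega_k$ modulo $t^k$. Hence $2-\operatorname{tr}g=\det(1-g)$ is divisible
  by $t^k$. Since $\ell_c(v_{c'})\ne0$ for $c\ne c'$, the trace has degree exactly
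  $\sum(1+\deg u)$, which lies between $2$ and $3r$. So the cycle has length at least $k/3$.

  Now cut $\gamma$ into at most $8M$ subpaths of length at most $k/7$. Any two of them trace a
  forest, so their intersection is connected or empty. Adding one subpath to the union of the
  previous ones thus increases the Betti number by less than $8M$. If $\gamma$ is reduced, each
  subpath is embedded.

  2. Say that a non-zero vector $\xi\in\FF[t,t^{-1}]^2$ is aligned with $c$ if
  $\deg\ell_c(\xi)<\deg\xi$. This holds for at most one $c$. If $\xi$ is not aligned with $c$,
  then $g_c(u)\xi$ has larger degree than $\xi$ and is aligned with $c$. Consequently, if we start
  between two letters of a word, the degree of $\xi$ increases at every letter in at least one of
  the two directions.

  Take two paths with the same label, the first one being the given path. Let $x,x'$ be their
  states and $l,l'$ their levels at corresponding vertices. The difference $l-l'$ is constant.
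  Along an edge, taken upwards in an ordinary step and downwards in step $25$, we have an exact
  formula
  \[
    x\longmapsto g_c(u)x-t^{l_0}\rho .
  \]
  Here $l_0$ is the lower level, and $c$, $u$ and the vector $\rho$ are determined by the label.
  Therefore $\xi=x-t^{l-l'}x'$ is transformed exactly by the letters of the word. Moreover
  $\deg\xi<l$ everywhere.

  Along $r$ edges the level changes by at most $1+r/49$. Choose a vertex between two letters, at
  position $10k$ or $10k+1$. Its level $l$ is at most $1.3k$, so that there are at least $3l$
  letters on each side. Within these letters the level stays below $2l$. Hence $\deg\xi<-l$ at the
  chosen vertex. This means that $t^{-l}x$ and $t^{-l'}x'$ have the same coefficients of
  $t^{-1},\dots,t^{-2l}$.

  The last non-zero coefficient of $t^{-l}x$ is that of $t^{-l}$. This excludes $l'<l$. It also
  excludes $l'>l$, since the second vertex would be bad. So $l=l'$ and $x=x'$, and the two paths
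  coincide.

  3. Let $\psi_s$ be the normalized indicator function of layer $s$ in some block. By
  Lemma~\ref{lem:expansion}, the adjacency operator of an ordinary step, divided by $d$, is within
  $2\sqrt q/d$ of $\psi_s\psi_{s-1}^*$.

  Let $\theta_s$ be the proportion of the layer lying in $X$. No edge joins $X$ to a vertex
  outside $X$ which is not bad, so that $\theta_{s-1}(1-\theta_s-1/q)\le4q/d^2$. Thus
  $\theta_{s-1}\ge1/2$ implies $1-\theta_s\le1/q+8q/d^2$. In step $25$ we have
  $1-\theta_{25}\le1-\theta_{24}+1/q$. Since the first layer is contained in $X$, we conclude by
  induction.
\end{proof}

\bigskip

We now introduce the group of voltages. Fix a prime $p$ and put $w=(8L)^6+1$. Let
$A=\langle\zeta\rangle$ be a group of roots of unity whose order is a power of $p$ greater than
$w$. Put
\[
  H=1+\varpi M_2\big(\ZZ[\zeta][\varpi]/(\varpi^w)\big),
\]
and define $N$ in the same way with $\ZZ[\zeta]\otimes\RR$ in place of $\ZZ[\zeta]$. Then $N$ is
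a simply connected nilpotent Lie group and $H$ is a lattice in it. An integral basis identifies
$H\subset N$ with $\ZZ^D\subset\RR^D$, and Lebesgue measure is a Haar measure.

The group $A$ acts on $N$ and $H$ by $\varpi\mapsto a\varpi$, and we put $\Lambda=H\rtimes A$. The
dilation $\delta:\varpi\mapsto2\varpi$ commutes with $A$, so it is an automorphism of
$N\rtimes A$. Let $\Delta$ be its Jacobian.

A \emph{cube} is a subset $Q$ of $N\rtimes A$ which lies in one coset of $N$, and is there a
product of bounded non-degenerate intervals. For large $n$, let $\mu_{Q,n}$ be the uniform
probability on $\Lambda\cap\delta^n(Q)$. Its coordinates are independent, and each one takes at
least $c_Q2^n$ values, for some $c_Q>0$.

Fix cubes $Q_0\subset N$ and $Q_1,\dots,Q_J$, and a partition of $\{1,\dots,d\}$ into sets
$I_1,\dots,I_J$ with $|I_j|\ge d/2J$. We give independent random \emph{voltages} $h_e\in\Lambda$
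to the upward edges of $X^+$, as follows. In step $1$ of block $n$, the law is $\mu_{Q_j,n}$ when
the upper index is in $I_j$. In the other ordinary steps of block $n$ it is $\mu_{Q_0,n}$. In step
$25$ the voltage is trivial. The voltage of a path is the product of those of its edges, from
right to left, reversed edges carrying inverse voltages. We denote by $E_e$ the matrix unit
associated with $e$.

\begin{prp}\label{prp:voltages}
  Assume that $q$ is large, and that $k_0$ is large in terms of $q$ and of the cubes. Then the
  following holds with positive probability.
  \begin{enumerate}
  \item Every non-constant, cyclically reduced closed path in $X^+$, with lowest level $k$ and
    length at most $Lk$, has non-trivial voltage.
  \item In every ordinary step of every block,
    $\big\|\sum_eE_e\otimes(\lambda(h_e)-\mathbb E\lambda(h_e))\big\|\le d^{3/4}$.
  \end{enumerate}
\end{prp}

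\begin{proof}
  1. Fix such a path. The $A$-component of its voltage is not random, and we may assume that it is
  trivial. The $N$-component is a polynomial map of degree less than $w$ in the coordinates of the
  $h_e$. We claim that this map is not identically $1$.

  In the traced subgraph, choose a maximal tree containing the edges of colour $0$, and set the
  $N$-components on this tree equal to $1$. By Lemma~\ref{lem:tower}, the path crosses the other
  edges $r\le(8L)^3$ times in all. These crossings spell a non-empty reduced word
  $e_1^{\pm1}\cdots e_r^{\pm1}$. The voltage is then
  $\prod_i x_{e_i}(\beta_i\varpi)^{\pm1}$, where $x_e$ is the $N$-component on $e$ and
  $\beta_i\in A$.

  The algebra $\ZZ[\zeta]\otimes\RR$ maps onto $\CC$, so we may take complex coefficients. Choose
  $b_e\in M_2(\CC)$ with $b_e^2=0$ such that the matrices $1+b_e$ are free generators of a free
  group. For instance, we can use the conjugates of one of the Sanov matrices by the powers of the
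  other. Choose a polynomial $f$ of degree at most $r$ with $f(0)=0$ and $f(\beta_i)=1$ for all
  $i$, and put $x_e=1+f(\varpi)b_e$. The product $\prod_i(1\pm f(\beta_i\varpi)b_{e_i})$ has degree
  at most $r^2<w$, and it differs from $1$ at $\varpi=1$. This proves the claim.

  The path lies in blocks $n\ge mk-1$. By the Schwartz--Zippel lemma, its voltage is trivial with
  probability at most $C2^{-mk}\le Cq^{-5Lk}$, where $C$ depends on $w$ and the cubes. Degrees in
  $X^+$ are at most $q^3$, so for large $k_0$ there are at most $q^{4Lk}$ paths to consider at
  level $k$. The total probability of failure tends to $0$ as $k_0\to\infty$.

  2. Fix an ordinary step, in block $n$ and at level $k$. Let $Z$ be the sum of the operator in
  the statement and of its adjoint, and let $\tau$ be the canonical trace. Put $M=7LwD$ and
  $\ell=4(M+1)k$.

  The entries of $Z^\ell$ are supported in a set of at most $(C\ell2^n)^{wD}$ elements of
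  $\Lambda$, where $C$ depends on $N\rtimes A$ and the cubes. We have $2^n\le q^{6Lk}$, and the
  step has at most $2dq^{2k}$ vertices. For large $k_0$ the product of the size of the support by
  the number of vertices is at most $q^{Mk}$.

  Bound the norm of each entry by its $\ell^1$-norm and apply the Cauchy--Schwarz inequality. This
  bounds $\|Z\|^{2\ell}$ by the size of the support times
  $(\operatorname{Tr}\otimes\tau)(Z^{2\ell})$. Expand the trace over closed paths. Those which use
  some edge exactly once have expectation zero. Hence
  \[
    \mathbb E\|Z\|^{2\ell}\le q^{Mk}\,4^\ell\,\mathcal N,
  \]
  where $\mathcal N$ bounds the number of closed paths of length $2\ell$ from a given origin which
  use each of their edges at least twice.

  By Lemma~\ref{lem:tower}, such a path traces a graph of Betti number at most $b=(64(M+1))^2$.
  Remove repeatedly the leaves other than the origin. The remaining core has $a\le\ell$ edges, and
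  its degrees are at most $2b+1$. Degrees in the step are equal to $d$, so a depth-first traversal
  shows that there are at most $(4d)^a$ possible cores with $a$ edges.

  The path spends at least $2a$ steps in the core. So it makes at most $\ell-a$ steps away from
  the core, with at most $d$ choices each. Its steps back towards the core are forced. Therefore
  \[
    \mathcal N\le\sum_{a\le\ell}(4d)^a(2b+3)^{2\ell}d^{\ell-a}\le(C'd)^\ell,
  \]
  where $C'$ depends only on $M$. For large $q$, Markov's inequality gives
  \[
    \mathbb P(\|Z\|>d^{3/4})\le q^{Mk}(4C'd^{-1/2})^\ell\le q^{Mk-\ell/4}=q^{-k}.
  \]
  There are at most $48m$ ordinary steps at each level, so the total probability of failure again
  tends to $0$.
\end{proof}

\bigskip

For $f\in C_c(N\rtimes A)$ we define $r_nf\in\CC\Lambda$ by
$r_nf(h)=\Delta^{-n}f(\delta^{-n}h)$. We have $r_n(f^*)=(r_nf)^*$, and the convergence of Riemann
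sums gives
\begin{equation}\label{eq:riemann}
  \|r_nf\|_1\to\|f\|_1,\qquad \|r_n(f*g)-r_nf*r_ng\|_1\to0 .
\end{equation}
On $\mathcal H=\ell^2(\{n\ge n_0\})\otimes\ell^2(\Lambda)$, let $S$ be the shift $n\mapsto n+1$,
and put
\[
  \mathsf j(f)=\operatorname{diag}\big(\lambda(r_{n_0}f),\lambda(r_{n_0+1}f),\dots\big),\qquad
  \mathsf i(f)=\operatorname{diag}\big(\lambda(r_{n_0}f),0,0,\dots\big).
\]

\begin{prp}\label{prp:approx}
  Let $\mathcal F\subset C_c(N\rtimes A)$ be finite and let $\eta>0$. There exist $n_0\ge1/\eta$,
  a countable torsion-free group $\Gamma_0\supset H$ with an action of $A$ extending the one on
  $H$, unit vectors $\psi,\psi'$ in some $\CC^R$, and elements $V(f)$, $V_0(f)$ of
  $M_R(\Cr\Gamma)$, where $\Gamma=\Gamma_0\rtimes A$, with the following properties for all
  $f\in\mathcal F$.
  \begin{enumerate}
  \item $\|V_0(f)-\psi'\psi^*\otimes\lambda(r_{n_0}f)\|\le\eta$.
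  \item The space $\ell^2(\Gamma)^R$ and a direct sum of copies of $\mathcal H$ embed
    isometrically in one Hilbert space, independently of $f$, in such a way that $V(f)$ and
    $V_0(f)$ are within $\eta$ of the corresponding direct sums of copies of $S\mathsf j(f)$ and
    $S\mathsf i(f)$. Here all operators are extended by zero.
  \end{enumerate}
\end{prp}

\begin{proof}
  Take for $Q_0$ a small cube around $1$, and approximate the functions in $\mathcal F$ by step
  functions. By uniform continuity we obtain cubes $Q_1,\dots,Q_J$ and scalars $c_j(f)$ such that,
  for all large $n$,
  \begin{equation}\label{eq:cubes}
    \Big\|r_nf-\sum_jc_j(f)\,\mu_{Q_0,n}^{*47}*\mu_{Q_j,n}\Big\|_1\le\eta/2 .
  \end{equation}
  We then take $q$ large, then $k_0$ large, and choose voltages as in
  Proposition~\ref{prp:voltages}. The added edges get trivial voltage, except for one edge in each
  loop at $*$; these carry a finite generating set of $\Lambda$.

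  Let $P$ be the covering of $X$ in which an edge $e$ from $v$ to $v'$ lifts to edges from $(v,h)$
  to $(v',h_eh)$. It is connected, $\Lambda$ acts freely on it, and it is immersed in $B$.

  \smallskip\noindent\emph{The group.} Consider a closed path in $P$ made of fewer than $200$
  pieces. An added edge lies in no longer piece, so the path cannot run through a whole added
  path. Up to homotopy it therefore avoids the added edges, and its pieces are reduced.

  Start the path at a vertex of lowest level $k$, splitting one piece if necessary. By
  Lemma~\ref{lem:tower}, a piece starting at level $l$ has length less than $20l$, so it ends at a
  level at most $2l$. The total length is thus at most $20\cdot2^{200}k\le Lk$. By
  Proposition~\ref{prp:voltages} the cyclic reduction of its projection to $X$ is constant. So $P$
  satisfies $C(200)$.

  Let $\Gamma\supset\Lambda$ be the group of the first section. The $A$-component of the voltage
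  of an edge depends only on its label. This defines a homomorphism $\pi_1(B)\to A$, which factors
  through $\Gamma$ and extends the projection $\Lambda\to A$. Its kernel $\Gamma_0$ in $\Gamma$ is
  torsion-free, by Proposition~\ref{prp:sheets} and because $H$ is torsion-free.

  \smallskip\noindent\emph{The operators.} Let $K_s$ be the function on the oriented edges of $B$
  which is supported on the upward edges of step $s$, and is equal there to $1/d$ in an ordinary
  step and to $q^{k-k'}$ in step $25$. Then $\|K_s^P\|\le1$. Let $K_{1,j}$ be the restriction of
  $K_1$ to the edges with upper index in $I_j$, and put
  \[
    T_j^Z=K_{49}^Z\cdots K_2^ZK_{1,j}^Z .
  \]
  We define $T_{j,0}^Z$ in the same way, with $K_{1,j}$ further restricted to block $n_0$.

  In an ordinary step, a central vertex of $B$ has at most $d$ edges and a non-central one has at
  most $dq$. In step $25$, a vertex of $B$ has at most $q^{10}$ edges. So the successive numbers
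  $\sigma^-(K_1),\dots,\sigma^-(K_{49})$ are bounded by the terms of the sequence
  \[
    \underbrace{d^{-1/2},\,2,\ \dots,\ d^{-1/2},\,2}_{12\text{ pairs}},\quad q^5,\quad
    \underbrace{d^{-1/2},\,2,\ \dots,\ d^{-1/2},\,2}_{12\text{ pairs}} .
  \]
  The same holds for $\sigma^+(K_{49}),\dots,\sigma^+(K_1)$. All initial products of this sequence
  are $O(q^{-1/2})$. Proposition~\ref{prp:transfer} gives
  \begin{equation}\label{eq:transfer}
    WT_j^YW^*=\bigoplus\nolimits_\alpha T_j^{P_\alpha}+O(q^{-1/2}),
  \end{equation}
  and likewise for $T_{j,0}$.

  Let us compute $T_j^P$ on block $n$, working first on the covering of the full graph $X^+$. By
  Lemma~\ref{lem:expansion} and Proposition~\ref{prp:voltages}, the ordinary steps $s>1$ and the
  restricted first step are respectively
  \[
    \psi_s\psi_{s-1}^*\otimes\lambda(\mu_{Q_0,n})+O(q^{-1/4}),\qquad
    (1_{I_j}\psi_1)\psi_0^*\otimes\lambda(\mu_{Q_j,n})+O(q^{-1/4}).
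  \]
  Step $25$ is a contraction which maps $\psi_{24}\otimes\xi$ to $\psi_{25}\otimes\xi$. Passing to
  $X$ compresses each of these operators, and changes each $\psi_s$ by $O(q^{-1/2})$ according to
  Lemma~\ref{lem:tower}. So on block $n$
  \begin{equation}\label{eq:block}
    T_j^P=\frac{|I_j|}{d}\,\psi_{49}\psi_0^*\otimes\lambda(\mu_{Q_0,n}^{*47}*\mu_{Q_j,n})
    +O(q^{-1/4}),
  \end{equation}
  where $\psi_0$ and $\psi_{49}$ now denote the normalized indicator functions of the layers in
  $X$. The constants are absolute. Different blocks have orthogonal domains and orthogonal ranges,
  so the errors do not add up.

  Put $V(f)=\sum_jc_j(f)\frac d{|I_j|}T_j^Y$, and define $V_0(f)$ in the same way with the
  $T_{j,0}^Y$. We embed $\mathcal H$ in $\ell^2(P)$ by means of the vectors $\psi_0$ of the
  successive blocks. For large $q$, point 2 follows from (\ref{eq:cubes}), (\ref{eq:transfer}) and
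  (\ref{eq:block}).

  Finally, the labels of block $n_0$ occur only once in $X$. Choose the representatives of their
  $\Gamma$-orbits in $Y$ among the vertices $(v,1)$ of one sheet. Then $T_{j,0}^Y$ is exactly the
  finite matrix $T_{j,0}^P$ over $\CC\Lambda$, seen as a matrix over $\CC\Gamma$. So point 1
  follows from (\ref{eq:cubes}) and (\ref{eq:block}).
\end{proof}

\section{Euler classes and divisibility of the unit}

We now draw the $K$-theoretic consequences of Proposition~\ref{prp:approx}. For a finite group $A$
and an $A$-$C^*$-algebra $\mathcal B$, we use the natural identifications
$K_0^A(\mathcal B)=KK^A(\CC,\mathcal B)=K_0(\mathcal B\rtimes A)$ of the Green--Julg theorem
\cite{Julg}. We denote trivial representations by $\varepsilon$. So if $A$ acts on a group $H$,
we have a map $\varepsilon_*:K_0^A(C^*H)\to R(A)$.

\bigskip

The first step uses the Toeplitz algebra of Pimsner and Voiculescu \cite{PV} for the automorphism
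$\delta$. We keep the groups $A$, $H$ and $N$ associated with the prime $p$ in the previous
section.

\begin{prp}\label{prp:euler}
  There exist a countable torsion-free group $\Gamma_0\supset H$, with an action of $A$ extending
  the one on $H$, and a class $y\in K_0^A(C^*H)$, such that $\varepsilon_*(y)\ne0$ and $y$
  vanishes in $K_0^A(\Cr\Gamma_0)$.
\end{prp}

\begin{proof}
  Put $\mathcal A=C^*(N\rtimes A)$, and let $\mathfrak n$ be the Lie algebra of $N$. The de Rham
  operator of an invariant metric on $N$ has an index $y_\infty\in K_0^A(C^*N)=K_0(\mathcal A)$,
  see \cite{Kasparov,BCH}. This index is represented on the Hilbert module
  $C^*N\otimes\bigwedge\mathfrak n_\CC^*$, graded by parity, so that
  \[
    \varepsilon_*(y_\infty)=\sum\nolimits_i(-1)^i\big[{\textstyle\bigwedge^i}\mathfrak n_\CC^*\big]
    \in R(A).
  \]
  The eigenvalues of $\zeta$ on $\mathfrak n_\CC$ are Galois conjugates of
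  $\zeta,\dots,\zeta^{w-1}$, and none of them is $1$. Hence the character of
  $\varepsilon_*(y_\infty)$ does not vanish at $\zeta$.

  Apply Proposition~\ref{prp:approx} to a sequence $\eta_\nu\to0$, and to finite sets increasing
  to a countable $L^1$-dense subset of $C_c(N\rtimes A)$. We index the resulting objects by $\nu$,
  and we write $n_\nu$ for the value of $n_0$. By (\ref{eq:riemann}), the maps $\mathsf i$,
  $\mathsf j$ and $r_{n_\nu}$ define $*$-homomorphisms which are contractive for the $L^1$-norm.
  They extend to
  \[
    \mathsf i,\mathsf j:\mathcal A\to\prod B(\mathcal H_\nu)\big/\bigoplus B(\mathcal H_\nu),
    \qquad \rho:\mathcal A\to\prod C^*\Lambda\big/\bigoplus C^*\Lambda .
  \]
  Let $\mathcal D$ be the $C^*$-algebra generated by $S\mathsf j(\mathcal A)$ and
  $S\mathsf i(\mathcal A)$. It contains $\mathsf j(\mathcal A)$, $\mathsf i(\mathcal A)$ and
  $S\mathsf j(\mathcal A)S^*$.

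  The formula $\delta f=\Delta^{-1}f\circ\delta^{-1}$ defines an automorphism of $\mathcal A$. It
  is homotopic to the identity through the dilations $\varpi\mapsto\theta\varpi$, $1\le\theta\le2$.
  We have an orthogonal decomposition
  \[
    \mathsf j(a)=\mathsf i(a)+S\,\mathsf j(\delta a)\,S^* .
  \]
  Conjugation by the isometric columns $(\cos\theta,\ \sin\theta\,S)^t$ shows that $\mathsf j$ and
  $S\mathsf jS^*$ induce the same map $K_0(\mathcal A)\to K_0(\mathcal D)$. Therefore
  $\mathsf j_*=\mathsf i_*+\mathsf j_*$, and $\mathsf i_*=0$.

  By point 2 of Proposition~\ref{prp:approx}, a $*$-polynomial without constant term has
  asymptotically the same norm on the $V(f)$, $V_0(f)$ as on the $S\mathsf j(f)$, $S\mathsf i(f)$.
  We obtain a $*$-homomorphism
  \[
    \Phi:\mathcal D\to\prod M_{R_\nu}(\Cr\Gamma_\nu)\big/\bigoplus M_{R_\nu}(\Cr\Gamma_\nu).
  \]
  By point 1 and the identity $\mathsf i(a^*b)=(S\mathsf i(a))^*S\mathsf i(b)$, the map
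  $\Phi\circ\mathsf i$ is $\rho$ followed by the corner embeddings
  $x\mapsto\psi_\nu\psi_\nu^*\otimes x$.

  Write $y_\infty=[e]-[e_0]$, where $e_0$ is a scalar projection and $e-e_0$ is a matrix over
  $\mathcal A$. Lift the image of $e$ under the unitization of $\rho$ to projections $e_\nu$ over
  $C^*\Lambda$, and put $y_\nu=[e_\nu]-[e_0]\in K_0^A(C^*H)$.

  Since $\Phi_*\mathsf i_*(y_\infty)=0$, the corner images of $(e_\nu)$ and $e_0$ are stably
  equivalent in the quotient. Lifting the equivalence shows that $y_\nu$ vanishes in
  $K_0(\Cr\Gamma_\nu)$ for large $\nu$. On the other hand, the image of $r_nf$ in $C^*A$ converges
  to that of $f$. So $\varepsilon_*(y_\nu)=\varepsilon_*(y_\infty)$ for large $\nu$, and we take
  $y=y_\nu$.
\end{proof}

The next lemma trades the finite group for a torsion-free one. We call \emph{coefficients} of an
element of $R(A)$ its coordinates in the basis of characters.

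\begin{lem}\label{lem:removal}
  Let a cyclic $p$-group $A$ act on a countable torsion-free group $\Gamma_0$, and let $H$ be an
  invariant nilpotent subgroup. Let $y\in K_0^A(C^*H)$ have an image divisible by $p^k$ in
  $K_0^A(\Cr\Gamma_0)$, and let $a$ be a coefficient of $\varepsilon_*(y)$. Then there is a
  countable torsion-free group $G$ such that $a[1]\in p^kK_0(\Cr G)$.
\end{lem}

\begin{proof}
  Let $\mathcal O$ be the Cuntz algebra $\mathcal O_{p^k+1}$. For any $C^*$-algebra $\mathcal B$,
  the group $K_0(\mathcal B\otimes\mathcal O)$ is killed by $p^k$, and the kernel of
  $K_0(\mathcal B)\to K_0(\mathcal B\otimes\mathcal O)$ is $p^kK_0(\mathcal B)$.

  Let $\chi$ be a faithful character of $A$. The lens space $S^{2r-1}/A$ has
  $K^0=R(A)/(1-\chi)^r$ \cite{Atiyah}. Since $(1-\chi)^{|A|}\in pR(A)$, this group is $R(A)/p^k$
  modulo $p^k$ when $r$ is large. Leary's version \cite{Leary} of the Kan--Thurston theorem
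  \cite{KT} provides a finite, locally CAT(0) cubical complex $BQ$ with a homology equivalence to
  this lens space. Its fundamental group $Q$ is torsion-free, has the Haagerup property
  \cite{CCJJV}, and maps to $A$.

  By the universal coefficient theorem \cite{RS}, every homomorphism $R(A)\to\ZZ/p^k$ is the
  pairing of flat bundles with a class in $KK(C(BQ),\mathcal O)$. We apply this to the homomorphism
  given by the chosen coefficient, and we let $z\in K_0(C^*Q\otimes\mathcal O)$ be the image of
  the class under assembly. For each character $\chi'$ of $A$, the class $\chi'_*(z)\in\ZZ/p^k$ is
  then the chosen coefficient of $\chi'$.

  For an $A$-$C^*$-algebra $\mathcal B$, consider the map
  \[
    \Theta:KK^A(\CC,\mathcal B)\to KK^Q(\CC,\mathcal B)\to KK(C^*Q,\mathcal B\rtimes Q)
    \to K_0((\mathcal B\rtimes Q)\otimes\mathcal O)
  \]
  composed of inflation, full descent \cite{Kasparov} and product with $z$. It is additive and
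  natural in $\mathcal B$. Put $\Pi=H\rtimes Q$. Then $\Theta(y)\in K_0(C^*\Pi\otimes\mathcal O)$
  satisfies $\varepsilon_*\Theta(y)=a$. Moreover it vanishes in
  $K_0(\Cr(\Gamma_0\rtimes Q)\otimes\mathcal O)$, because the image of $y$ is divisible by $p^k$.

  The group $\Pi$ is torsion-free. It has a subgroup of finite index which is the product of $H$
  by a subgroup of $Q$, so it has the Haagerup property. By the theorem of Higson and Kasparov
  \cite{HK}, $\Theta(y)$ is the image under the maximal assembly map of a $K$-homology class of
  $B\Pi$ with coefficients in $\mathcal O$. This class maps to $a$ in the $K$-homology of a point.

  Embed $\Pi$ in a countable, torsion-free, acyclic group $E$. The union of the iterated mitoses
  of \cite{BDH} will do, since it is built by direct products and HNN extensions. As $BE$ has the
  $K$-homology of a point, $\Theta(y)$ maps to $a[1]$ in $K_0(C^*E\otimes\mathcal O)$.

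  Now put
  \[
    G=(\Gamma_0\rtimes Q)*_\Pi E .
  \]
  This group is torsion-free. The homomorphism $C^*\Pi\to\Cr G$ factors through $C^*E$ and also
  through $\Cr(\Gamma_0\rtimes Q)$. Hence $a[1]=0$ in $K_0(\Cr G\otimes\mathcal O)$.
\end{proof}

Let us say that an integer $a$ is \emph{$p$-negligible} if for every $k$ there is a countable
torsion-free group $G$ such that $a[1]\in p^kK_0(\Cr G)$. This property is unchanged when $a$ is
multiplied by an integer prime to $p$. The following argument is modelled on the use of power
operations in the proof of May's nilpotence conjecture \cite{MNN}.

\begin{lem}\label{lem:power}
  If $j\ge1$ and $p^j$ is $p$-negligible, then so is $p^{j-1}$.
\end{lem}

\begin{proof}
  Fix $k$, and put $a=p^j$ and $b=p^{k+1}$. Choose $G$ with $a[1]\in bK_0(\Cr G)$. There are
  projections $e$, $e'$ over $\Cr G$ such that $a[1]+b[e]=b[e']$. After adding a trivial
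  projection to both of them, we may assume that $1_a\oplus(1_b\otimes e)$ is equivalent to
  $1_b\otimes e'$.

  Let $A=\ZZ/p$ act on $G^p$ by cyclic permutation. The $p$-th tensor power of the equivalence is
  $A$-invariant. Expanding it, we get in $K_0^A(\Cr G^p)$
  \[
    [(\CC^a)^{\otimes p}]\,[1]+[(\CC^b)^{\otimes p}]\,[e^{\otimes p}]+x
    =[(\CC^b)^{\otimes p}]\,[e'^{\otimes p}],
  \]
  where $x$ collects the mixed terms. These terms are permuted freely by $A$, and each of them has
  a factor $1_b\otimes e$. So $x$ is induced from a class divisible by $b$.

  For any $n$ we have in $R(A)$
  \[
    [(\CC^n)^{\otimes p}]=n\cdot1+\frac{n^p-n}{p}\,[\ell^2(A)] .
  \]
  For $n=b$ this is divisible by $p^k$. Hence the class $y=[(\CC^a)^{\otimes p}]\in R(A)$ has an
  image divisible by $p^k$ in $K_0^A(\Cr G^p)$. Its coefficient at a non-trivial character is
  $p^{j-1}(a^{p-1}-1)$, and the second factor is prime to $p$. We conclude by
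  Lemma~\ref{lem:removal}, with $H$ trivial.
\end{proof}

Let $\mathcal Q$ be the universal UHF algebra, i.e.\ the tensor product of infinitely many copies
of $M_p(\CC)$ for every prime $p$.

\begin{thm}\label{thm:main}
  There exist a two-generator torsion-free group $G$ and a subgroup $G_\infty\subset G$ with the
  following properties.
  \begin{enumerate}
  \item The algebra $\Cr G$ contains $\mathcal Q$ as a unital subalgebra. In particular
    $[1]\in K_0(\Cr G)$ is divisible by every positive integer.
  \item For every countable group $\Gamma$, the map $K_*(\Cr\Gamma)\to K_*(\Cr(\Gamma\times G))$
    kills all torsion classes. In particular, if $\Gamma$ is the fundamental group of the Klein
    bottle, then $\Gamma\times G$ is finitely generated and torsion-free, and
    $\kappa_{\Gamma\times G}$ is not injective.
  \item For every countable group $\Gamma$, the group $K_*(\Cr(\Gamma\times G_\infty))$ is a
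    rational vector space. Hence the $K$-theory of this algebra with finite coefficients vanishes,
    and the kernel of $\kappa_{\Gamma\times G_\infty}$ is exactly the torsion subgroup of
    $(\Gamma\times G_\infty)^{\rm ab}$.
  \end{enumerate}
\end{thm}

\begin{proof}
  1. Fix a prime $p$. By Proposition~\ref{prp:euler} and Lemma~\ref{lem:removal}, some non-zero
  integer is $p$-negligible. Hence so is some power of $p$, and by Lemma~\ref{lem:power} so is
  $1$. We thus get a countable torsion-free group $G'_p$ and a class $x\in K_0(\Cr G'_p)$ with
  $px=[1]$.

  Let $G_p$ be the free product of $G'_p$ with infinitely many copies of $\ZZ$. In $K_0(\Cr G_p)$
  every class of positive trace is the class of a projection \cite{DR}. Moreover $\Cr G_p$ has
  stable rank one \cite{DHR}, so it has cancellation of projections. The unit is therefore a sum
  of $p$ equivalent orthogonal projections, that is, $M_p(\CC)$ embeds unitally in $\Cr G_p$.

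  Let $G_\infty$ be the restricted direct product of countably infinitely many copies of each
  $G_p$. Its reduced $C^*$-algebra is the minimal tensor product of those of the factors, so it
  contains $\mathcal Q$ unitally. Finally, the construction of Higman, Neumann and Neumann
  \cite{HNN} embeds $G_\infty$ in a two-generator torsion-free group $G$.

  2. The inclusion of $\Cr\Gamma$ factors through $\Cr\Gamma\otimes\mathcal Q$, whose $K$-theory
  is $K_*(\Cr\Gamma)\otimes\QQ$. For $\Gamma=\langle a,b\mid bab^{-1}=a^{-1}\rangle$, the element
  $a$ has order two in $\Gamma^{\rm ab}$, and therefore in $(\Gamma\times G)^{\rm ab}$. Its class
  in $K_1(\Cr\Gamma)$ is torsion, so it vanishes in $K_1(\Cr(\Gamma\times G))$.

  3. Let $\Gamma_n$ be the product of $\Gamma$ with the first $n$ factors of $G_\infty$. Then
  $K_*(\Cr(\Gamma\times G_\infty))$ is the inductive limit of the groups $K_*(\Cr\Gamma_n)$. The
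  remaining factors still provide a unital copy of $\mathcal Q$. So the map from
  $K_*(\Cr\Gamma_n)$ to the limit factors through $K_*(\Cr\Gamma_n)\otimes\QQ$. It follows that
  the limit is divisible and torsion-free. The kernel of $\kappa$ thus contains the torsion
  subgroup, and the converse inclusion is the theorem of Elliott and Natsume \cite{EN}.
\end{proof}

\begin{rque}
  A discrete group is $K$-amenable exactly when the class of its trivial representation comes from
  the $K$-homology of the reduced algebra \cite{Cuntz}. The group $G$ fails this in a strong way:
  since $[1]$ is divisible by every integer, every even Fredholm module over $\Cr G$ has index
  zero on the unit. The full algebra behaves differently, because its trivial representation takes
  the value $1$ on $[1]$. We do not claim that $G$ can be chosen finitely presented.
\end{rque}

\end{document}
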